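# Spiders for every Lie type: cubic presentations of tilting categories, and webs of type D

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuperberg's spider problem asks for generators and relations for the monoidal category generated by the fundamental representations of a quantum group. We prove that in every Lie type this category is generated in degree two, with relations in degree three. With tilting modules as the objects, this holds over every field and for every $q$, including roots of unity and algebraic groups in positive characteristic. For generic $q$ we also give a closed-form presentation in type $D_n$, including both half-spin representations.

## 1. Introduction

McNamara and Savage [MS] construct a full functor from their spin Brauer category to representations of the spin and pin groups. They identify its kernel as the negligible ideal, but do not give generators for it. They point to two further goals: webs of types $B$ and $D$, and tilting modules in positive characteristic. Both are cases of the problem, posed by Kuperberg [Ku] for generic $q$, of presenting the representation category itself.

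### Previous results

I had no access to the literature, so attributions and novelty claims are from memory.

- **Generic $q$.** Presentations are known in rank at most two [Ku], in type $A$ [CKM], in type $C$ [BERT], and for the orthogonal group without spinors [BW]. I also recall a recent solution in type $B$ by Bodish, Elias and Rose [BER].
- **Type $D$ with spinors.** Wenzl [We] found generators of the centralizer algebras. McNamara and Savage [MS2] constructed a full functor from a quantum spin Brauer category.
- **Tilting modules.** Presentations are known in type $A$ [El] and, with restrictions on the parameters, in some further cases, including $C_2$ [Bo] and orthogonal groups [BT].

I know of no earlier solution for general $D_n$, or for $F_4,E_6,E_7,E_8$, even at generic $q$. Nor do I know an earlier proof that tilting categories are finitely presented in general.

### The theorem for all types

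Let $\mathfrak g$ be a complex semisimple Lie algebra with fundamental weights $\omega_i$, $i\in I$. Order dominant weights by dominance, and put $|\sum a_i\omega_i|=\sum a_i$.

Let $k$ be any field and $q\in k^\times$, with a root of $q$ fixed in $k$ so that the powers $q^{(\lambda,\mu)}$ are defined. Let $\mathrm{Rep}$ be the category of finite-dimensional type 1 weight modules for Lusztig's divided-power quantum group. For $q=1$, these are the representations of the simply connected split group over $k$.

Let $T_i$ be the indecomposable tilting module of highest weight $\omega_i$. For generic $q$ it is the fundamental representation. For a word $w=i_1\cdots i_m$, put
$$T_w=T_{i_1}\otimes\cdots\otimes T_{i_m},\qquad \operatorname{wt}w=\omega_{i_1}+\dots+\omega_{i_m}.$$
Let $\mathrm{Fund}$ be the monoidal category with words as objects and morphism spaces $\operatorname{Hom}(T_w,T_{w'})$. Its additive Karoubi envelope is the category of all tilting modules.

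We use the following finite set of **generators**:

- the crossings $c_{ij}:ij\to ji$ given by the braiding, and their inverses;
- for each word $x$ of length one or two, and each word $u$ with $\operatorname{wt}u<\operatorname{wt}x$, a basis of $\operatorname{Hom}(T_u,T_x)$ (*up vertices*) and a basis of $\operatorname{Hom}(T_x,T_u)$ (*down vertices*).

A *layer* is a generator tensored with identities on both sides. A *diagram* is a composite of layers. It is *bounded by $\nu$* if every word in the composite, including its source and target, has weight $\le\nu$. A **cubic relation** is a linear relation, valid in $\mathrm{Fund}$, among diagrams bounded by a single weight $\nu$ with $|\nu|\le3$.

**Theorem A.** *For all $\mathfrak g$, $k$ and $q$, these generators and the cubic relations present $\mathrm{Fund}$ as a $k$-linear monoidal category.*

*The following finite list of relations suffices. For each $\nu$ with $|\nu|\le3$, choose diagrams bounded by $\nu$ that give bases of the morphism spaces between words of weight $\le\nu$. Expand in these bases every identity, and every composite, bounded by $\nu$, of a basis diagram with one layer.*

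Degree three is optimal: for $\mathfrak{sl}_2$, the zigzag relation does not follow from the circle and crossing relations. The coefficients in Theorem A are determined by finite linear algebra. I do not give closed formulas for them in general. In type $D$ with generic $q$, the next theorem gives a presentation with every coefficient explicit.

### Type D

Let $n\ge3$ and $k=\mathbb C(q^{1/4})$. Put
$$z=q-q^{-1},\quad [r]=\frac{q^r-q^{-r}}{z},\quad d=[2n-1]+1,\quad D=\prod_{i=1}^{n-1}(q^i+q^{-i}),\quad \eta=(-1)^n.$$
Take the free $k$-linear ribbon category on an unoriented strand $V$, oriented strands $S_+,S_-$, and coupons
$$\gamma:V\otimes S_\pm\to S_\mp,\qquad b:S_+\otimes S_\eta\to\mathbf 1,\qquad b':\mathbf 1\to S_+\otimes S_\eta .$$
Write $c$ for the braiding, $\theta$ for the twist, $\sigma=c_{V,V}$, and $\cup,\cap$ for the cup and cap of $V$. The letter $S$ stands for either $S_\pm$. Define
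$$\gamma_0=1_S,\qquad \gamma_r=\gamma(1_V\otimes\gamma_{r-1}),\qquad \gamma^\dagger=(1_V\otimes\gamma)(\cup\otimes1_S).$$
Let $H:S_\alpha^*\otimes S_\beta\to S_{-\alpha}^*\otimes S_{-\beta}$ be the planar diagram with one $V$-rung joining two vertical spinor strands, both of whose vertices are rotations of $\gamma$. Let $E$ be the cap followed by the cup on $S_\pm^*\otimes S_\pm$.

Let $\mathcal W_n$ be the quotient by these relations, for all choices of sign:

$$\theta_V=q^{2n-1},\qquad \theta_S=q^{n(2n-1)/4},\qquad \dim V=d,\qquad \dim S=D, \tag{W1}$$

$$\sigma-\sigma^{-1}=z(1-\cup\cap), \tag{W2}$$

$$\gamma_2\big((\sigma+q^{-1})\otimes1_S\big)=q^{-n}\,{\cap}\otimes1_S, \tag{W3}$$

$$c_{S,V}c_{V,S}=q-q^{1-n}z\,\gamma^\dagger\gamma, \tag{W4}$$

$$E=D\prod_{j=1}^{\lfloor n/2\rfloor}\frac{H^2-[n-2j]^2}{[n]^2-[n-2j]^2}, \tag{W5}$$

$$bb'=1,\qquad b'b=\prod_{j=1}^{\lfloor n/2\rfloor}\frac{\theta_{S_+\otimes S_\eta}-q^{4j(n-j)}}{1-q^{4j(n-j)}}. \tag{W6}$$

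For the remaining fundamental representations, adjoin objects $\Lambda_r$, $2\le r\le n-2$, and trivalent vertices $\iota_r:\Lambda_r\rightleftarrows S_+^*\otimes S_{(-1)^r}:p_r$, subject to

$$p_r\iota_r=1,\qquad \iota_rp_r=\prod_{\substack{0\le s\le n,\ s\ne r\\ s\equiv r\ (2)}}\frac{H^2-[n-s]^2}{[n-r]^2-[n-s]^2}. \tag{W7}$$

**Theorem B.** *There is a fully faithful ribbon functor $\mathcal W_n\to\mathrm{Rep}\,U_q(\mathfrak{so}_{2n})$ sending $V,S_\pm$ to the vector and half-spin modules. With (W7) adjoined, it gives an equivalence with $\mathrm{Fund}$.*

The proofs of the two theorems are independent. Section 5 shows that the expectation of [MS] that their functor remains full in positive characteristic is false.

**Borrowed ideas.** Filtering morphisms by highest weight follows [El] and [AST]. The Clifford relation (W3) follows [MS, MS2]. The rung operator and its spectrum appear in [We], and (W5) is a form of the Fierz identity. The use of the twist in §4 is modelled on Kostant's Casimir proof that flag varieties are cut out by quadrics.

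## 2. A Koszul lemma for tilting modules

Write $\Delta(\lambda)$ and $\nabla(\lambda)$ for the Weyl and dual Weyl modules. A module is *good* if it is filtered by dual Weyl modules, and *tilting* if it and its dual are good. We use these standard facts [Lu, Chs. 27, 29, 32; Do; Ri].

- $\mathrm{Rep}$ is a rigid braided highest weight category.
- $\operatorname{Ext}^r(\Delta(\lambda),\nabla(\mu))$ is $k$ if $r=0$ and $\lambda=\mu$, and is zero otherwise.
- $M$ is good if and only if $\operatorname{Ext}^1(\Delta(\lambda),M)=0$ for all $\lambda$.
- Tensor products of good modules are good.

Thus each $T_w$ is tilting, and $\operatorname{Hom}(T_w,\nabla(\lambda))=0$ unless $\lambda\le\operatorname{wt}w$. If $\lambda=\operatorname{wt}w$, this space is spanned by a surjection. Its kernel $K_w$ is good, with factors $\nabla(\mu)$ for $\mu<\lambda$.

A *good surjection* is a surjection of good modules with good kernel. Equivalently, it is a surjection of good modules that stays surjective under every $\operatorname{Hom}(\Delta(\mu),-)$. A *lower set* is a finite, downward closed set of dominant weights. The facts above give:

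- **(G1)** Maps from tilting modules lift along good surjections.
- **(G2)** Composites and tensor products of good surjections are good surjections. If a good surjection onto $N$ factors through $f:M\to N$ with $M$ good, then $f$ is a good surjection.
- **(G3)** A good module with factors in a lower set $\Omega$ has a *cover*: a good surjection from a finite sum of modules $T_w$ with $\operatorname{wt}w\in\Omega$.

For (G3), cover each factor and lift using (G1).

Put $T=\bigoplus_iT_i$, $A=\bigoplus_\lambda\nabla(\lambda)$ and $A_m=\bigoplus_{|\lambda|=m}\nabla(\lambda)$. Let
$$\delta:\Delta(\lambda+\mu)\to\Delta(\lambda)\otimes\Delta(\mu)$$
send the highest vector to the product of the highest vectors. These maps are coassociative, so their duals make $A$ an associative algebra.

Fix surjections $T_i\to\nabla(\omega_i)$. Multiplication gives $\pi:T^{\otimes m}\to A_m$. Put
$$R=\ker(\pi:T^{\otimes2}\to A_2),\qquad R_a=T^{\otimes(a-1)}\otimes R\otimes T^{\otimes(m-a-1)}.$$

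**Lemma 1.** *The map $\pi$ is nonzero on every $T_w$. For $m\ge2$, all intersections of the $R_a$ are good, and*
$$\bigoplus_{a<b}R_a\cap R_b\longrightarrow\bigoplus_aR_a\longrightarrow T^{\otimes m}\xrightarrow{\ \pi\ }A_m\longrightarrow0 \tag{1}$$
*is exact after applying $\operatorname{Hom}(P,-)$, for every tilting module $P$.*

*Proof.* **Step 1: $A$ is Koszul.** We use the following facts about based modules over $\mathbb Z[v^{\pm1}]$ [Lu, §§27.1–27.3].

Tensor products of Weyl modules have canonical bases, independent of bracketing. The map $\delta$ sends the canonical basis injectively into the canonical basis. So does $1\otimes\delta\otimes1$, by uniqueness of the bar-invariant lifts defining these bases. Each basis is partitioned into cells $B[\nu]$, and these maps respect the cells. Adding cells in an order refining decreasing dominance gives a filtration by submodules, whose $\nu$-layer is a sum of copies of $\Delta(\nu)$.

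In particular, $\delta$ stays injective over $k$. Hence the multiplication maps of $A$ are surjective, which proves the first assertion.

Consider the cobar complex in degree $\lambda$. Its $r$-th term is
$$\bigoplus_{\substack{\mu_1+\dots+\mu_r=\lambda\\ \mu_j\ne0}}\Delta(\mu_1)\otimes\cdots\otimes\Delta(\mu_r),\qquad 1\le r\le|\lambda|,$$
and its differential is an alternating sum of maps $1\otimes\delta\otimes1$. In the canonical bases, the differentials are integer matrices independent of $v$. The dimensions of the cohomology groups over $k$ therefore do not depend on $q$.

For $q=1$, the algebra $A$ is the multihomogeneous coordinate ring $\bigoplus_\lambda H^0(G/B,\mathcal L_\lambda)$. Graded by $|\lambda|$, this ring is Koszul in every characteristic [IM; BK, §3.5]. This means that the complex has cohomology only for $r=|\lambda|$. The same then holds for all $q$, so $A$ is Koszul.

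**Step 2: the Koszul syzygies are good.** As a complex of vector spaces, the cobar complex is the direct sum of its cell layers. So each layer is exact except in the top degree. Since $\operatorname{End}\Delta(\nu)=k$, the $\nu$-layer is $\Delta(\nu)$ tensored with a complex of vector spaces. By the long exact sequences, the top cohomology of the whole complex has a Weyl filtration.

Let $Q=\ker(A_1\otimes A_1\to A_2)$, and define $Q_a\subset A_1^{\otimes m}$ in the same way as $R_a$. Dualizing shows that $Q^{(m)}=\bigcap_aQ_a$ is good. Put $Q^{(1)}=A_1$.

By Backelin's criterion [PP, Ch. 2, §4], Koszulity also implies that $A_1^{\otimes m}$ has a basis in which every $Q_a$ is a coordinate subspace.

**Step 3: passing from $A_1$ to $T$.** Let $K=\ker(T\to A_1)$, a good module. Choose a vector space splitting $T=A_1\oplus K$. Then
$$R=Q\oplus(A_1\otimes K)\oplus(K\otimes A_1)\oplus(K\otimes K).$$
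Decompose $T^{\otimes m}$ according to which positions carry $K$. Each $R_a$ respects this decomposition. It contains an entire summand if position $a$ or $a+1$ carries $K$. Otherwise it imposes the condition $Q$ inside a run of factors $A_1$.

Tensoring the bases from Step 2 over these runs makes all the $R_a$ coordinate subspaces. Also $\sum_aR_a=\ker\pi$. Hence (1), continued to the left by the higher intersections, is a bounded exact complex.

Filter $T^{\otimes m}$ by the number of factors in $K$. This is a filtration by submodules. The associated graded module of $\bigcap_aR_a$ is a sum of tensor products of copies of $K$ and of modules $Q^{(j)}$. So $\bigcap_aR_a$ is good. Every partial intersection is a tensor product of such full intersections and copies of $T$, and is also good.

Good modules are acyclic for $\operatorname{Hom}(P,-)$, so this functor preserves exactness of the complex. ∎

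Duality reverses tensor products, exchanges Weyl and dual Weyl modules, permutes the $T_i$, and preserves dominance. Everything in this section therefore has a version with arrows reversed. Our generators and relations have the same symmetry, so the arguments of the next section can also be dualized.

## 3. Proof of Theorem A

Let $\mathcal C$ be the category given by the generators and all cubic relations, and let $F:\mathcal C\to\mathrm{Fund}$ be the evident functor. We allow formal finite direct sums of words, and write $T$ also for the sum of the one-letter words.

For a lower set $\Omega$, let $\mathcal C_\Omega\subset\mathcal C$ be the subcategory spanned by diagrams all of whose words have weight in $\Omega$. By definition,
$$F\text{ is faithful on }\mathcal C_{\le\nu}\text{ whenever }|\nu|\le3. \tag{2}$$
Every morphism lies in some $\mathcal C_\Omega$. It suffices to show that $F$ is fully faithful on each of them.

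### 3.1 Braids and sorting

Sliding a generator past one strand is a cubic relation, as is invertibility of the crossings. Hence $\mathcal C$ is braided.

Suppose that each of $f,f':x\to x'$ is a crossing or an identity between two-letter words. For some $t\ne0$, the map $F(f-tf')$ lands in $K_{x'}$, so it factors through a cover of $K_{x'}$. By (2), we get a skein relation in $\mathcal C$:
$$f=tf'+\text{a linear combination of terms (up vertex)}\circ\text{(down vertex)}. \tag{3}$$

Totally order $I$. For $i<j$, let $s_{ij}:ij\to ji$ be the multiple of $c_{ij}$ with $\pi F(s_{ij})=\pi$. Let $w_\lambda$ be the weakly decreasing word of weight $\lambda$.

Sorting a word $w$ of weight $\lambda$ by the $s_{ij}$ gives an isomorphism $\phi_w:w\to w_\lambda$. By the braid relations it is independent of the sorting sequence. Thus
$$\phi_{x\,ji\,y}\circ(1_x\otimes s_{ij}\otimes1_y)=\phi_{x\,ij\,y}. \tag{4}$$
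By (3), each crossing is a multiple of some $s_{ij}^{\pm1}$ or of an identity, plus terms through lower weights. With (4), this gives:

**(B)** A braid $w\to w_\lambda$ with $r$ crossings is a multiple of $\phi_w$ plus a combination of diagrams
$$\text{braid}\circ\text{up layer}\circ\text{down layer}\circ\text{braid},$$
each with fewer than $r$ crossings.

### 3.2 Fullness

We define morphisms $\partial:Y(m)\to T^{\otimes m}$ in $\mathcal C$, where $Y(m)=Y^{\rm up}(m)\oplus Y^{\rm sw}(m)$.

Put $Y(0)=0$. For $m=1,2$, let $Y^{\rm up}(m)$ be the sum of the sources of all up layers whose target has length $m$, mapped by those layers. Put $Y^{\rm sw}(1)=0$. Put $Y^{\rm sw}(2)=\bigoplus_{i<j}ij$, with $ij$ mapped to $ij\oplus ji$ by $(1,-s_{ij})$. For $m\ge3$, put
$$Y(m)=\bigoplus_{a=1}^{m-1}T^{\otimes(a-1)}\otimes Y(2)\otimes T^{\otimes(m-a-1)},$$
with the induced map and decomposition.

Grade the summands by the weight of their targets. In degree $\lambda$ we obtain
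$$\partial:Y_\lambda=Y_\lambda^{\rm up}\oplus Y_\lambda^{\rm sw}\longrightarrow W_\lambda:=\bigoplus_{\operatorname{wt}w=\lambda}w.$$
All words in $Y_\lambda^{\rm up}$ have weight $<\lambda$. Every up layer with target of weight $\lambda$ is a component of $\partial$.

Let $\Phi=(\phi_w):W_\lambda\to w_\lambda$, and let $\iota:w_\lambda\to W_\lambda$ be the inclusion. By (4), and by telescoping along sorting sequences,
$$\Phi\partial|_{Y_\lambda^{\rm sw}}=0,\qquad 1-\iota\Phi=\partial h\quad\text{for some }h:W_\lambda\to Y_\lambda^{\rm sw}\text{ in }\mathcal C_{\le\lambda}. \tag{5}$$

For $m=1,2$, the map $F\partial$ is a good surjection onto $\ker\pi$. Indeed, a cover of each $K_x$ factors through the up vertices, and
$$R=F\partial\big(FY^{\rm sw}(2)\big)\oplus\bigoplus_{i\ge j}K_{ij},$$
so (G2) applies. Together with Lemma 1, this shows that
$$\operatorname{Hom}(P,FY_\lambda)\to\operatorname{Hom}(P,FW_\lambda)\to\operatorname{Hom}(P,\nabla(\lambda)) \tag{6}$$
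is exact for all $\lambda$ and all tilting $P$.

In inductions on $\Omega$, we choose a maximal $\lambda\in\Omega$ and put $\Omega'=\Omega\setminus\{\lambda\}$. A word is *top* if it has weight $\lambda$, and *low* if its weight lies in $\Omega'$. Every top word is isomorphic to $w_\lambda$ in $\mathcal C_\Omega$.

**Lemma 2.** *$F$ is full on $\mathcal C_\Omega$.*

*Proof.* Induct on $\Omega$. Maps between low words lift by induction.

Let $x$ be low and $f:T_x\to T_{w_\lambda}$. Since $\pi f=0$, (6) gives $F(\iota)f=F(\partial)g$ for some $g$. By (5), $f=F(\Phi\partial)g^{\rm up}$, where $g^{\rm up}$ is the component in $FY_\lambda^{\rm up}$. This component is a map between sums of low words, so it lifts. Maps from top words to low words lift by the dual argument.

Finally, an endomorphism of $T_{w_\lambda}$ is a scalar plus a map into $K_{w_\lambda}$. The latter factors through a cover by low words, so it lifts by the preceding cases. ∎

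### 3.3 Removing peaks

A *peak of weight $\lambda$* is a diagram consisting of an up layer, then a braid $\beta$ on words of weight $\lambda$, then a down layer.

**Lemma 3.** *Every peak of weight $\lambda$ lies in $\mathcal C_{<\lambda}$. Consequently, every morphism of $\mathcal C_\Omega$ between low words lies in $\mathcal C_{\Omega'}$.*

*Proof.* Induct on the number of crossings of $\beta$. Let $\mathsf A$ be the set of strands of $\beta$ that start at the up vertex, and $\mathsf B$ the set that end at the down vertex. Each has at most two elements. So we can totally order the strands in such a way that both sets are intervals.

By (3), switching a crossing multiplies the peak by a nonzero scalar, modulo composites of two peaks with fewer crossings. We may therefore assume that $\beta$ is *layered*: at each crossing, the earlier strand passes over the later one.

A layered braid is determined up to isotopy by the endpoints of its strands, since the strands can be placed in parallel planes. Hence $\beta=\beta''\beta'$, where both factors are layered and the strands between them stand from left to right in the chosen order.

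In $\beta'$, the strands of $\mathsf A$ are adjacent at both ends, and no other strand lies in a plane between theirs. So $\beta'$ consists of at most one crossing between them, followed by a braid in which they run parallel. By naturality, the up vertex and this possible crossing slide to the top of $\beta'$. Likewise, the down vertex and at most one crossing slide to the bottom of $\beta''$. The two braids left outside are on words of weight $<\lambda$.

It remains to treat the middle part.

- If $\mathsf A\cap\mathsf B=\varnothing$, the interchange law lets us apply the down vertex first. All words then have weight $<\lambda$.
- Otherwise, $\mathsf A\cup\mathsf B$ is an interval of at most three strands, of total weight $\nu$ say. The middle part is $1\otimes f\otimes1$, where $f\in\mathcal C_{\le\nu}$ has source and target of weight $<\nu$. By Lemma 2, $Ff=Ff'$ for some $f'\in\mathcal C_{<\nu}$. By (2), $f=f'$. So the middle part lies in $\mathcal C_{<\lambda}$.

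For the last assertion, note that each layer joins comparable weights, and only crossings preserve weight. Since $\lambda$ is maximal in $\Omega$, every visit to weight $\lambda$ in a diagram between low words is a peak. ∎

### 3.4 Syzygies

**Lemma 4.** *For every $\lambda$ there is a morphism $\partial':Y'_\lambda\to Y_\lambda$ in $\mathcal C_{\le\lambda}$ such that $\partial\partial'=0$ in $\mathcal C$, and*
$$\operatorname{Hom}(P,FY'_\lambda)\to\operatorname{Hom}(P,FY_\lambda)\to\operatorname{Hom}(P,FW_\lambda)$$
*is exact for every tilting $P$.*

*Proof.* Let $Z_m$ be the kernel of $F\partial$ on $FY(m)$. We know that $Z_1$ and $Z_2$ are good. The exact sequence
$$0\to(Z_2\otimes T)\oplus(T\otimes Z_2)\to Z_3\to R_1\cap R_2\to0$$
shows that $Z_3$ is good and that $Z_3\to R_1\cap R_2$ is a good surjection.

For $m\le3$, cover the degree $\nu$ part of $Z_m$ by words of weight $\le\nu$. Lift this cover to $\mathcal C_{\le\nu}$ by Lemma 2. This defines $\partial':Y'(m)\to Y(m)$. We have $\partial\partial'=0$ by (2), and exactness by (G1).

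For $m\ge4$, let $Y'(m)$ be the sum of all objects of total degree $m$ of the two forms
$$T^{\otimes *}\otimes Y'(3)\otimes T^{\otimes *},\qquad T^{\otimes *}\otimes Y(2)\otimes T^{\otimes *}\otimes Y(2)\otimes T^{\otimes *}.$$
Map the first kind to two adjacent summands of $Y(m)$ using $\partial'$. On the second kind, take the difference of the two maps that apply $\partial$ to one factor $Y(2)$. Then $\partial\partial'=0$, by the case $m=3$ and the interchange law.

Suppose $g:P\to FY(m)$ is killed by $F\partial$. By Lemma 1, its image in $\bigoplus R_a$ is a sum of boundaries of maps $P\to R_a\cap R_b$. Each $R_a\cap R_b$ receives a good surjection from the corresponding summand of $FY'(m)$. That summand is of the first kind if $b=a+1$, and of the second kind otherwise.

Lift these maps and subtract their boundaries from $g$. We may then assume that $g$ lands in
$$\bigoplus_aT^{\otimes(a-1)}\otimes Z_2\otimes T^{\otimes(m-a-1)}.$$
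Each of these summands lies in some $T^{\otimes *}\otimes Z_3\otimes T^{\otimes *}$. So each component of $g$ lifts to a summand of the first kind. All constructions respect the grading by $\lambda$. ∎

### 3.5 Faithfulness

We prove by induction on $\Omega$ that $F$ is faithful on $\mathcal C_\Omega$.

**Low to low.** This follows from Lemma 3 and the induction hypothesis.

**Low to top.** Let $x$ be low and $f\in\mathcal C_\Omega(x,w_\lambda)$. We first claim that
$$f=\Phi\partial g\quad\text{for some }g\in\mathcal C_\Omega(x,Y_\lambda^{\rm up}).$$
Every diagram from $x$ to $w_\lambda$ ends with an up layer followed by a braid. By (B), and induction on the number of crossings in that final braid, we may replace the braid by some $\phi_w$. This proves the claim.

Now suppose $Ff=0$. By (5),
$$\partial(g-h\partial g)=\iota\Phi\partial g=\iota f,$$
and $F$ kills this morphism. By Lemmas 4 and 2, there is $y\in\mathcal C_\Omega(x,Y'_\lambda)$ with
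$$F(g-h\partial g)=F(\partial'y).$$
Taking components in $Y_\lambda^{\rm up}$ gives $Fg=F((\partial'y)^{\rm up})$. These are maps between sums of low words, so $g=(\partial'y)^{\rm up}$. By (5),
$$f=\Phi\partial g=\Phi\partial\partial'y=0.$$

**Top to low.** This is the dual argument.

**Top to top.** Let $f\in\mathcal C_\Omega(w_\lambda,w_\lambda)$ satisfy $Ff=0$. By (B), $f$ is a scalar plus a morphism factoring through low words. Looking at the $\lambda$-weight space shows that the scalar is zero.

Choose a cover of $K_{w_\lambda}$ by low words, and a cover of its kernel by low words. Lift them to
$$P_1\xrightarrow{p_1}P_0\xrightarrow{p_0}w_\lambda$$
in $\mathcal C_\Omega$. By the low-to-top case, $p_0p_1=0$. By that case, (G1) and Lemma 2, every morphism in $\mathcal C_\Omega$ from a low word to $w_\lambda$ factors through $p_0$. Thus $f=p_0g$ with $g$ in $\mathcal C_\Omega$.

Since $Fg$ lands in $\ker Fp_0$, (G1) and Lemma 2 give $Fg=F(p_1g_1)$ for some $g_1$ in $\mathcal C_\Omega$. By the top-to-low case, $g=p_1g_1$. Hence $f=p_0p_1g_1=0$.

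This completes the induction, so $F$ is an isomorphism of categories.

Finally, the bases in the statement of Theorem A exist by Lemma 2. The listed relations reduce any diagram bounded by $\nu$ to a combination of basis diagrams, one layer at a time. They therefore imply all cubic relations. ∎

## 4. Proof of Theorem B

### 4.1 The relations hold

Normalize $(\epsilon_i,\epsilon_j)=\delta_{ij}$. We use the standard ribbon structure and the Reshetikhin–Turaev functor [Tu], together with the following standard facts.

- The twist on $L(\lambda)$ is $q^{(\lambda,\lambda+2\rho)}$.
- A $V$-loop encircling $L(\lambda)$ acts by $\sum_i\big(q^{2(\lambda+\rho,\epsilon_i)}+q^{-2(\lambda+\rho,\epsilon_i)}\big)$.
- $V\otimes V=L(2\epsilon_1)\oplus\Lambda^2V\oplus\mathbf 1$, and $\sigma$ acts on the summands by $q,-q^{-1},q^{1-2n}$.
- $V\otimes S_\pm$ is the sum of its Cartan component and $S_\mp$.
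- $S_+^*\cong S_\eta$, and $S_\alpha^*\otimes S_\beta=\bigoplus M_r$ over $0\le r\le n$ with $(-1)^r=\alpha\beta$. Here $M_r=\Lambda^rV$ for $r<n$, and $M_n$ is one of the two halves of $\Lambda^nV$.

These facts and the quantum dimension formula give (W1) and (W2).

Choose nonzero maps $\gamma:V\otimes S_\pm\to S_\mp$. By multiplicity one, $\gamma\gamma^\dagger$ is a nonzero scalar on each of $S_\pm$. The two scalars agree, because their traces are the same theta graph. Rescale one of the two maps $\gamma$ so that
$$\gamma\gamma^\dagger=[n]. \tag{7}$$

The operator $\sigma+q^{-1}$ kills $\Lambda^2V$, and $L(2\epsilon_1)$ does not occur in $S\otimes S^*$. So the left side of (W3) is a multiple of ${\cap}\otimes1$. Compose with ${\cup}\otimes1$ and use $d=[n](q^{n-1}+q^{1-n})$. The multiple is
$$(q^{1-2n}+q^{-1})[n]/d=q^{-n}.$$
Read backwards, this calculation also shows that (7) holds in $\mathcal W_n$.

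The double braiding on $V\otimes S$ is $q$ on the Cartan component and $q^{1-2n}$ on the other summand. The operator $\gamma^\dagger\gamma$ acts on them by $0$ and $[n]$. This proves (W4), and also
$$(c_{S,V}c_{V,S})^{-1}=q^{-1}+q^{n-1}z\,\gamma^\dagger\gamma.$$

A $V$-loop around $S_\alpha^*\otimes S_\beta$ consists of a clasp with one strand and an inverse clasp with the other. Expanding both clasps gives the operator
$$d+(q^n-q^{-n})z[n]-z^2H^2=d+z^2\big([n]^2-H^2\big).$$
For the highest weight $\lambda$ of $M_r$, the absolute values of the coordinates of $\lambda+\rho$ are $0,\dots,n$ with $n-r$ omitted. So the same loop acts on $M_r$ by $d+z^2([n]^2-[n-r]^2)$. Therefore
$$H^2|_{M_r}=[n-r]^2.$$
This proves (W5), and shows that the product in (W7) is the projection onto $\Lambda^rV$.

The twist on $M_{2j}$ is $q^{4j(n-j)}$. So (W6) holds when $b,b'$ are the projection and inclusion of the trivial summand. We obtain a ribbon functor $G:\mathcal W_n\to\mathrm{Rep}$.

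### 4.2 Closed diagrams

We use two standard consequences of the Kauffman relations in (W1) and (W2), obtained by making diagrams descending.

- A $V$-tangle $\mathbf 1\to V^{\otimes2r}$ is a combination of braids applied to $\cup^{\otimes r}$.
- A $V$-tangle $V^{\otimes r}\to V^{\otimes r}$ is a combination of braids and tangles factoring through $V^{\otimes(r-2)}$.

The coefficients are Laurent polynomials in $q$. At $q=1$, these reductions are valid in the Brauer category.

Omitting identity factors, (W3) gives
$$\gamma_r\sigma_i=-q^{-1}\gamma_r+q^{-n}\gamma_{r-2}\cap_i. \tag{8}$$
Composing with $\sigma_i^{-1}$ gives a similar formula for $\gamma_r\sigma_i^{-1}$.

Rotating (W5) through a quarter turn gives:

**(F)** The identity of $S_\pm\otimes S_\pm^*$ is a combination of diagrams consisting of a spinor cap and a spinor cup joined by $r\le2\lfloor n/2\rfloor$ strands $V$. In particular, $S_\pm\otimes S_\pm^*$ is a retract of a sum of such powers $V^{\otimes r}$.

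**Lemma 5.** $\operatorname{End}_{\mathcal W_n}(\mathbf 1)=k$.

*Proof.* Since $G$ exists, the empty diagram is nonzero. We must reduce every closed diagram to a scalar.

Counting the ends of oriented spinor paths shows that there are equally many coupons $b$ and $b'$. Drag each $b$ directly below a $b'$ and apply (W6). This removes these coupons. The spinor edges now form an oriented link. If it is empty, the Kauffman relations finish the proof.

Otherwise, (F) lets us perform any oriented band move on this link, at the cost of adding $V$-edges and taking linear combinations. To see this, choose the band thin enough to miss the $V$-edges, use (7) to arrange that both ends lie on $S_+$-edges, and bring those edges together along the band.

Every nonempty oriented link can be turned into the unknot by oriented band moves: cut the bands of a connected Seifert surface. So we may assume that the spinor link is a round circle. By (W1) we may take its framing to be flat, with all vertices pointing inward.

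Write (W4) as
$$c_{V,S}=c_{S,V}^{-1}\big(q-q^{1-n}z\,\gamma^\dagger\gamma\big).$$
This replaces each crossing of $V$ over the circle by terms in which $V$ passes under it. The whole $V$-tangle can then be pulled inside the circle.

We are left with traces of morphisms $\gamma_{2r}(x\otimes1_S)$, where $x$ is a braid applied to $\cup^{\otimes r}$. By (8), the braid can be removed, up to a scalar and terms with smaller $r$. By (7), $\gamma_{2r}(\cup^{\otimes r}\otimes1_S)=[n]^r$. Induction on $r$ and $\dim S=D$ finish the proof. ∎

### 4.3 A criterion for full faithfulness

Call an object $X$ of the additive envelope of $\mathcal W_n$ *tame* if there is a polynomial $p\in k[t]$ with $p(1)\ne0$ such that
$$p(\theta_X)=\sum_su_sv_s\qquad\text{for some }v_s:X\to\mathbf 1,\quad u_s:\mathbf 1\to X.$$
The unit is tame, and finite sums of tame objects are tame. By naturality of $\theta$, an object $X$ is tame as soon as some $p(\theta_X)$ with $p(1)\neq0$ factors through a tame object. In particular, retracts of tame objects are tame.

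**Lemma 6.** *If $X$ is tame, then $G:\operatorname{Hom}(\mathbf 1,X)\to\operatorname{Hom}(\mathbf 1,GX)$ is bijective.*

*Proof.* For $f:\mathbf 1\to X$, naturality gives $\theta_Xf=f$. So
$$p(1)f=\sum_su_s(v_sf).$$
By Lemma 5, each $v_sf$ is a scalar, and it vanishes if $Gf=0$. This proves injectivity.

For $f:\mathbf 1\to GX$, the same identity reads $p(1)f=\sum_sG(u_s)\,(G(v_s)f)$. Each $G(v_s)f$ is a scalar, which proves surjectivity. ∎

**Lemma 7.** *Every $V^{\otimes r}$ is tame.*

*Proof.* Let $J_r\subset\operatorname{End}(V^{\otimes r})$ be the ideal spanned by morphisms factoring through smaller powers of $V$. By (W2), braids define a homomorphism
$$\mathcal H_r\to\operatorname{End}(V^{\otimes r})/J_r$$
from the Hecke algebra with relation $(\sigma_i-q)(\sigma_i+q^{-1})=0$.

Put $m=2\lfloor n/2\rfloor+2$, so that $m\le2n$. We first show that the sign idempotent $a_m\in\mathcal H_m$ maps to zero.

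For even $r$, let $\tau_r:V^{\otimes r}\to\mathbf 1$ be the partial trace of $\gamma_r$ over the spinor strand, summed over both signs. It is a spinor circle with $r$ outward legs. Because we sum over both signs, it is invariant under rotation by one leg. In a ribbon category, this says
$$\tau_r=q^{2n-1}\tau_r\sigma_1\cdots\sigma_{r-1}.$$
Applying (8) repeatedly gives
$$(1+q^{2n-r})\,\tau_r=q^{n-1}\sum_{i=1}^{r-1}(-q)^{1-i}\,\tau_{r-2}\cap_i\sigma_{i+1}\cdots\sigma_{r-1},\qquad \tau_0=2D. \tag{9}$$
This expresses $\tau_r$ as a combination of $V$-tangles with coefficients regular at $q=1$. At $q=1$, (9) is the Pfaffian recursion. So in the Brauer category this combination specializes to
$$2^{\,n-r/2}\sum_{\text{pairings }\mathsf p}(-1)^{\operatorname{crossings}(\mathsf p)}\,\mathsf p. \tag{10}$$

Bend $m$ legs of $\tau_{2m}$ upward to get $\ell\in\operatorname{End}(V^{\otimes m})$. Since $m$ is even, cutting the circle horizontally factors $\ell$ through $\bigoplus_\pm S_\pm\otimes S_\pm^*$. By (F), $\ell\in J_m$.

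On the other hand, (9) and the Kauffman reduction give $\ell\equiv y\pmod{J_m}$, where $y$ is a combination of braids with coefficients regular at $q=1$. By (10), $y$ specializes to
$$2^{n-m}\sum_{w\in\mathfrak S_m}\operatorname{sgn}(w)\,w.$$
Let $\chi$ be the character $\sigma_i\mapsto-q^{-1}$. Then $\chi(y)$ specializes to $2^{n-m}m!$, so it is nonzero. Since $y$ maps to zero and $ya_m=\chi(y)a_m$, the idempotent $a_m$ maps to zero.

The algebra $\mathcal H_r$ is split semisimple, with blocks indexed by partitions $\mu$ of $r$. For $r\ge m$, the ideal generated by $a_m$ consists of the blocks with at least $m$ rows. Thus, for every $r$, only partitions with fewer than $m$ rows survive modulo $J_r$.

The full twist braid acts on the block $\mu$ by $q^{2\sum_{(i,j)\in\mu}(j-i)}$. So $\theta_{V^{\otimes r}}$ acts there by $q^{e(\mu)}$, where
$$e(\mu)=\sum_{(i,j)\in\mu}\big(2n-1+2(j-i)\big)=\sum_j\mu'_j\,(2n+2j-2-\mu'_j)$$
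and $\mu'_j$ are the column lengths. For a surviving nonempty partition, every $\mu'_j<m\le2n$. Hence $e(\mu)>0$.

For $r>0$, the polynomial $p(t)=\prod_\mu(t-q^{e(\mu)})$, taken over the surviving partitions, therefore satisfies $p(1)\ne0$ and $p(\theta_{V^{\otimes r}})\in J_r$. Induction on $r$ proves the lemma. ∎

### 4.4 Conclusion

By rigidity, it suffices to show that $G$ is bijective on $\operatorname{Hom}(\mathbf 1,X)$ for every word $X$ in $V,S_\pm,S_\pm^*$.

If $X$ has an odd number of spinor letters, both spaces vanish. There are no such diagrams, and $GX$ has no zero weight.

Suppose the number is even. By (W6), the unit is a retract of $S_+\otimes S_\eta$ and of its dual. So $X$ is a retract of a word with equally many starred and unstarred spinor letters. By (7), $S_-$ is a retract of $V\otimes S_+$, and dually for $S_-^*$. Using the braiding and (F), we conclude that $X$ is a retract of a sum of powers of $V$. Lemmas 7 and 6 now apply, so $G$ is fully faithful.

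Adjoining (W7) only splits idempotents. Every new word is a retract of an old one, and (W7) removes all $\Lambda_r$-edges from diagrams between old words. The functor thus remains fully faithful. Up to isomorphism, its image consists exactly of the tensor products of fundamental representations. ∎

## 5. The spin Brauer functor in positive characteristic

In the last remark of [MS, §6], the authors expect their functor to tilting modules to be full in every characteristic other than two. This fails, so further generators, such as those of Theorem A, are needed.

**Proposition C.** *Over an algebraically closed field of characteristic $p>2$, the functor of [MS] is not full for even $N\ge3p$.*

*Proof.* Let $S$ now be the full spin module. We have
$$S\otimes S\cong\mathrm{Cl}(V)\cong\bigoplus_{r=0}^N\Lambda^rV$$
as $\mathrm{Pin}(V)$-modules. So $\dim\operatorname{End}(S\otimes S)\ge N+1$.

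A diagram with four spinor endpoints has two open spinor arcs, which pair the endpoints in one of three ways. Its closed spinor loops evaluate to traces of Clifford products. Since $N$ is even, these are combinations of products of the bilinear form. We are left with $V$-chords on the two arcs.

The Clifford relation reorders the ends of chords, modulo diagrams with fewer chords. It also removes chords with both ends on one arc. So for each pairing, the image is spanned, up to a fixed permutation of the four legs, by the powers of $\beta=\sum_ie_i\otimes e_i$, where the $e_i$ are an orthonormal basis of $V$.

The $e_i\otimes e_i$ are commuting involutions, so $\beta^p=\beta$. The image therefore has dimension at most $3p<N+1$. ∎
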